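# Branching foliations and horizontality without a stable bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hammerlindl and Potrie determined which Seifert manifolds carry a diffeomorphism with a splitting $E^s\oplus E^c\oplus E^u$, by proving that its branching foliations are horizontal. We treat chain recurrent diffeomorphisms that have only a splitting $E\oplus E^u$. We construct branching foliations tangent to $E$ on every closed 3-manifold, up to a finite cover, and prove that they are horizontal on circle bundles over higher-genus surfaces. In particular, the 3-sphere carries no robustly transitive and no stably ergodic diffeomorphism.

## 1. Introduction

Let $M$ be a closed connected 3-manifold. A $C^1$ diffeomorphism $f$ is *weakly partially hyperbolic* if it has a continuous invariant splitting $TM=E\oplus E^u$, with $\dim E^u=1$, such that for some $n$ and all $x$,
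$$\|Df^n|_{E^u_x}\|>\max\{1,\|Df^n|_{E_x}\|\}.$$
It is *strongly partially hyperbolic* if, in addition, $E$ has a dominated splitting $E^s\oplus E^c$ with $E^s$ uniformly contracted.

We call $f$ *chain recurrent* if every point lies on a periodic $\varepsilon$-pseudo-orbit for every $\varepsilon>0$. Since $M$ is connected, any two points are then joined by $\varepsilon$-pseudo-orbits. Transitive maps and volume-preserving maps are chain recurrent. The property passes to iterates and to lifts to finite covers.

### Previous results

In the strong case, Burago and Ivanov [BI] constructed branching foliations tangent to $E$ and excluded $S^3$. Building on [HP15, HPS], Hammerlindl and Potrie [HP] proved that these foliations are horizontal on circle bundles over higher-genus surfaces, and determined the Seifert manifolds that occur. Fenley and Potrie [FP] then proved that chain recurrent examples are collapsed Anosov flows when $\pi_1(M)$ has exponential growth. They also announce joint work with Hammerlindl that removes chain recurrence. All these results need $E^s$.

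Robust transitivity and stable ergodicity give only weak partial hyperbolicity of $f$ or $f^{-1}$ [DPU, BDP, BFP]. In that setting, the known obstructions *assume* a foliation transverse to $E^u$ [DPU, BBI, P15]. The existence of such a foliation is posed as a problem in [HP18, §6]. Potrie [P18, Question 1] asks:

- Is there any 3-manifold without robustly transitive, or stably ergodic, diffeomorphisms?
- Does $S^3$ carry such diffeomorphisms?
- Can a robustly transitive diffeomorphism of $\mathbb T^3$ be homotopic to the identity?

To my knowledge these questions have remained open.

### New results

**Theorem A.** *Let $f$ be weakly partially hyperbolic, with $M$ and $E^u$ orientable. Suppose that either*

*(a) $f$ is chain recurrent, or*

*(b) $|\det Df^n|_E|<1$ everywhere, for some $n\ge1$.*

*Then $E$ is tangent to a branching foliation, and is a uniform limit of tangent plane fields of Reebless foliations.*

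A leaf in a circle bundle is *vertical* if it contains a loop freely homotopic to a nonzero power of the fiber. A branching foliation is *horizontal* if it has no vertical leaf. We write $\operatorname{eu}(M)$ for the Euler number of the bundle.

**Theorem B.** *Let $f$ be a chain recurrent, weakly partially hyperbolic diffeomorphism of a Seifert manifold $M$.*

1. *If the base is not hyperbolic, then $M$ is flat with holonomy of order at most two, or has Nil geometry with holonomy in $\{\pm I\}\subset O(2)$. Conversely, each such manifold carries a volume-preserving, strongly partially hyperbolic diffeomorphism.*
2. *Suppose $M$ is an oriented circle bundle over a closed oriented surface $S$ of genus at least two, and $E^u$ is orientable. Then branching foliations tangent to $E$ exist, all of them are horizontal, and $|\operatorname{eu}(M)|\le|\chi(S)|$. If $E$ has a nowhere zero continuous section, then $M$ finitely covers $T^1S$.*

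Every case with hyperbolic base has a finite cover as in (2).

**Corollary C.** *If $f$ is weakly partially hyperbolic and satisfies (a) or (b), then $\widetilde M\cong\mathbb R^3$. No robustly transitive diffeomorphism, stably ergodic diffeomorphism, or volume-preserving diffeomorphism with a dominated splitting exists*

- *on $S^3$, or on any other closed 3-manifold not covered by $\mathbb R^3$;*
- *on an oriented circle bundle over a closed oriented surface $S$ of genus at least two with $|\operatorname{eu}(M)|>2|\chi(S)|$;*
- *in the homotopy class of the identity of $\mathbb T^3$.*

This answers all three questions above.

**Scope.** Theorem B replaces the stable bundle of [HP] by chain recurrence. The non-recurrent strong case remains the result of [HP]. I do not prove that the branching foliation is $f$-invariant, nor that the section hypothesis at the end of Theorem B(2) can be dropped.

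**Method.** Following an idea of Thurston [T], we approximate $E$ by a plane field that is integrable outside finitely many boxes. Pulling back by the dynamics makes each box thin and makes it cross some transverse segment many times, while the number of boxes stays fixed. The non-integrability of a box can be distributed among these crossings at will. Brouwer's theorem gives a distribution that uses only crossings which holonomy does not magnify. The non-integrability then disappears in the limit.

## 2. Background and notation

Foliations have $C^1$ leaves and a continuous tangent field. A *branching foliation* tangent to $E$ is a family of complete, boundaryless, immersed $C^1$ surfaces tangent to $E$ which cover $M$ and have no topological crossings. One can always add the limits of leaves to the family [BI, §7]. We do so, and discard duplicates as in [HP, §2].

We use the following facts.

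**(F1)** [BI, Theorem 7.2]. Let $E$ be a continuous co-oriented plane field on an oriented $M$, tangent to a branching foliation. Then there are a foliation $\mathcal F$ with $T\mathcal F$ arbitrarily close to $E$, and a continuous map $c$ arbitrarily close to the identity, which sends the leaves of $\mathcal F$ diffeomorphically onto the immersed leaves of the branching foliation. This statement involves no dynamics; compare [Ma].

**(F2)** [BBI; HP18, §6; C, Ch. 4]. The bundle $E^u$ is uniquely integrable and has no closed leaf. Any foliation transverse to $E^u$ is therefore Reebless, and its leaves are $\pi_1$-injective. If such a foliation exists, then either $\widetilde M\cong\mathbb R^3$ or $M$ is finitely covered by $S^2\times S^1$. Moreover, the length of an unstable arc in $\widetilde M$ is at most a constant times the volume of its unit neighborhood.

**(F3)** [Br]; see [HP, Theorem 1.6 and §4]. In a circle bundle as in Theorem B(2), a foliation without compact leaves can be isotoped so that each leaf is transverse to the fibers or is a union of fibers. Leaves of the second kind project to curves whose lifts to $\mathbb H^2$ are quasigeodesics. Also, by Waldhausen's theorem, a closed two-sided incompressible surface is isotopic to a union of fibers or to a surface transverse to the fibers.

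In §§3–6, assume the hypotheses of Theorem A. Put $\theta=10^{-6}$, and choose a smooth metric in which $E$ is within angle $\theta$ of $(E^u)^\perp$. Let $e^u$ be the positive unit section of $E^u$. Let $\mathcal N$ be the open cone of nonzero vectors at angle less than $\theta$ from $e^u$.

Let $\mathcal S$ be the set of $C^1$ diffeomorphisms $G$ such that $DG(v)\in\mathcal N$ and $|DG(v)|>2|v|$ for all nonzero $v\in\overline{\mathcal N}$. This is a $C^1$-open semigroup. Passing to an iterate, we assume $f\in\mathcal S$.

Give $M$ a real analytic structure, and choose an analytic vector field $X$ with values in $\mathcal N$. Write $B_r\subset\mathbb R^2$ for the open disc of radius $r$. After multiplying $X$ by a small constant, there are finitely many analytic *charts*
$$\Psi_a:\overline B_4\times[-5,5]\hookrightarrow M$$
in whose coordinates $(w,z)$ we have
$$X=\partial_z,\qquad E=\{dz=p_a(w,z)\cdot dw\},\qquad |p_a|\le10^{-3},$$
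and whose *cores* $\Psi_a(B_1\times(-1,1))$ cover $M$. Small affine subcharts of analytic flow boxes have these properties.

Let $\alpha$ be the 1-form with kernel $E$ and $\alpha(e^u)=1$. For $0<\kappa<1/2$, put
$$C_\kappa=\{v\ne0:\alpha(v)\ge\kappa|v|\}.$$
A smooth diffeomorphism $g$ is *$\kappa$-stretching* if $Dg(C_\kappa)\subset\mathcal N$ and $|Dg(X)|>1/\kappa$.

For a smooth plane field $\xi=\ker\omega$, let $\operatorname{curv}(\xi)$ be the support of $\omega\wedge d\omega$.

## 3. Concentrating and moving curvature

**Lemma 1.** *There are a smooth plane field $\xi$ at angle less than $\theta$ from $E$, and balls $B(x_i,r_i)$, $1\le i\le N$, which cover $\operatorname{curv}(\xi)$, such that the enlarged balls $\overline B(x_i,100r_i)$ are disjoint. The radii can be taken arbitrarily small.*

*Proof.* Cover $M$ by compact sets $A_1,\dots,A_J$. Take each to be the cube $[-1,1]^3$ in a coordinate cube $(-5,5)^3$ where all planes within angle $\theta$ of $E$ have slope less than $1/10$ over the $(x,y)$-plane.

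Start with any smooth $\xi$ at angle less than $\theta$ from $E$. We arrange inductively that $\operatorname{curv}(\xi)$ lies in finitely many balls as in the statement, together with a compact set $F$ disjoint from the enlarged balls and from $A_1,\dots,A_j$. Initially $F=M$ and there are no balls. After step $J$, the set $F$ is empty.

At step $j$, replace the third coordinate by the function that agrees with it on $y=0$ and is constant along $\xi\cap\ker dx$. This gives coordinates $(x,y,z)\in(-3,3)^3$ around $A_j$ in which
$$\xi=\ker(dz-p\,dx),\qquad \operatorname{curv}(\xi)=\operatorname{supp}p_y.$$
Let $a$ equal $p_y$ outside the old balls and $0$ inside them. Choose compactly supported cutoffs $\rho,\rho'$, with $\rho=1$ near $A_j$ and $\rho'=1$ near $\operatorname{supp}\rho$. Then
$$a=(1-\rho')a+(\rho'-\rho)a+\rho a.$$

Fix a small $\tau>0$. Suppose a summand $b$ of $p_y$ is supported in the layer $|y-k\tau|\le\tau$. Let $\beta\ge0$ be a narrow bump of integral one in that interval. We can replace $b$ by $\tilde b=\beta(y)\int b\,dy$, by adding $\int_{-\infty}^y(\tilde b-b)$ to $p$. The added function is compactly supported in the layer and is bounded by $2\int|b|\,dy$. Call this *sliding* $b$ to the position of the bump.

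Take a partition of unity $\eta_k(y)$ subordinate to these layers. Take another, $\vartheta_l(x,z)$ with $l\in\mathbb Z^2$, supported in the squares of half-side $\delta$ about $\delta l$. Fix a large integer $q$, and number the residues of $l$ modulo $q$ by $s(l)\in\{1,\dots,q^2\}$. Using bumps of width $\delta$,

- slide $\eta_k(\rho'-\rho)a$ to $y=k\tau+\tau/2$;
- slide $\eta_k\vartheta_l\rho a$ to $y=k\tau+s(l)\tau/(4q^2)$.

The total change in $p$ is $O(\tau)$, independently of $q$ and $\delta$. All supports move by $O(\tau)$.

Enclose each nonzero piece of the second kind in a new ball of radius $O(\delta)$. Two such pieces are at least $(q-2)\delta$ apart if they were slid to the same position. Otherwise they are at least $\tau/(4q^2)-2\delta$ apart. Let the new $F$ be the support of the curvature outside all the balls. It lies within $O(\tau)$ of the old $F\cap\operatorname{supp}(1-\rho)$. The new balls lie where $\rho'=1$, and away from the planes $y=k\tau+\tau/2$.

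Choosing $\tau$ small, then $q$ large, then $\delta$ small gives all the required disjointness and preserves the angle bound. ∎

**From now on $\xi$ and the $N$ balls are fixed.** If no ball is needed, add one, so that $N\ge1$.

Take normal coordinates at $x_i$, rescaled so that $B(x_i,r_i)$ is the unit ball and $e^u(x_i)$ is vertical. Since $r_i$ is small, on the ball of radius $100$ the cone $\mathcal N$ is within $2\theta$ of vertical and $\xi$ is within $3\theta$ of horizontal. The integral surfaces of $\xi$ through $(0,0,\pm2)$ therefore contain graphs $S_i^\pm$ over $[-20,20]^2$. Let $D_i\subset D_i'\subset S_i^-$ be the parts over $[-2,2]^2$ and $[-4,4]^2$.

Let $Y$ be any smooth vector field with values in $\mathcal N$. Flowing $D_i$ and $D_i'$ along $Y$ up to $S_i^+$ gives flow boxes $Q_i\subset Q_i'$. The $Q_i'$ are disjoint, their orbit segments (*fibers*) have length at most $1$, and $\overline B(x_i,r_i)\subset\operatorname{int}Q_i$. Since $\mathcal N$ is almost vertical:

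$(*)$ No curve in $Q_i'$ tangent to $\mathcal N$ meets both $Q_i$ and the side boundary of $Q_i'$.

For $K\ge1$, let
$$T_K=\Big\{t=(t_{ik})_{i\le N,\,k\le K}:\ t_{ik}\ge0,\ \sum_k t_{ik}=1\text{ for each }i\Big\}.$$

**Lemma 2.** *Given disjoint nonempty open sets $O_{ik}\subset\operatorname{int}D_i$, there is a smooth family of plane fields $\xi_t$, $t\in T_K$, such that:*

- *$\xi_t$ is transverse to $Y$, and equals $\xi$ outside the $Q_i$ and near their boundaries;*
- *$\operatorname{curv}(\xi_t)$ lies in the fibers over those $O_{ik}$ with $t_{ik}>0$.*

*Proof.* Identify $D_i$ with $[0,1]^2$. Trivialize $Q_i$ by parallel transport for $\xi$, first along the edge $y=0$ and then along the lines $x=\text{const}$. In the resulting coordinates on $[0,1]^3$, we have $\xi=\ker(dz-p\,dx)$, where $p|_{y=0}=0$ and $p_y$ has compact support in the interior. Thus $P(x,z)=p(x,1,z)$ has compact support in $(0,1)^2$.

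Choose smooth functions $\beta_k(y)$ that rise from $0$ to $1$ on disjoint compact subintervals of $(0,1)$ and are otherwise locally constant. Replace $p$ by
$$P(x,z)\sum_k t_{ik}\beta_k(y).$$
This changes nothing near $\partial Q_i$. The curvature now lies over $K$ disjoint rectangles, and vanishes over the $k$-th when $t_{ik}=0$.

Push forward by $\psi\times\mathrm{id}$, where $\psi$ is a compactly supported diffeomorphism of $(0,1)^2$ taking the $k$-th rectangle into $O_{ik}$ for every $k$. Near the top and bottom the plane field is $\ker dz$, so it is unchanged there. ∎

## 4. Pulling back by the dynamics

Given a $\kappa$-stretching $g$, apply §3 to $Y=g_*X$ and put
$$R_i=g^{-1}Q_i,\qquad R_i'=g^{-1}Q_i',\qquad \zeta_t=g^*\xi_t.$$
The $R_i'$ are flow boxes for $X$, with fibers of time-length at most $\kappa$.

The field $\zeta_t$ may be very steep inside $R_i$. Nevertheless, its integral curves follow $E$ in the following sense. Call a smooth plane field transverse to $X$ *$\varepsilon$-controlled* if, in each chart, every piecewise $C^1$ tangent curve $(\sigma(u),z(u))\in B_4\times[-4,4]$, $0\le u\le l$, with $|\sigma'|\le1$ satisfies
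$$\Big|z(l)-z(0)-\int_0^l p_a(\sigma,z)\cdot\sigma'\,du\Big|\le\varepsilon(1+l).\tag{1}$$

**Lemma 3.** *Given $\varepsilon>0$, every $\zeta_t$ is $\varepsilon$-controlled if $\kappa$ is small enough. The bound on $\kappa$ is independent of $g$, $K$, the $O_{ik}$ and $t$.*

*Proof.* Below, $o(1)$ denotes a quantity tending uniformly to zero with $\kappa$. The field $g^*\xi$ contains no vector of $C_\kappa$, so it is $o(1)$-close to $E$. Hence $z'-p_a\cdot\sigma'=o(1)$ outside the $R_i$.

Consider a maximal interval $[u_0,u_1]$ on which the curve lies in some $R_i'$, and suppose that the curve meets $R_i$ during this interval. The top and bottom of $R_i'$ are integral surfaces of $\zeta_t$, so the curve can enter or leave only through the side. Thus, unless the interval is all of $[0,l]$, this piece of the curve meets both $R_i$ and the side of $R_i'$. In particular there are finitely many such intervals.

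The fibers of $R_i'$ through this piece form a strip $z_-(u)\le z\le z_+(u)$, of height $d=z_+-z_-\le\kappa$. Its edges are tangent to $g^*\xi$. By uniform continuity of $p_a$,
$$z_\pm'-p_a(\sigma,z)\cdot\sigma'=o(1),\qquad d'=o(1).$$
So the interval contributes at most
$$\min d+o(1)(u_1-u_0)$$
to the left side of (1). If it is all of $[0,l]$, we are done.

Otherwise, we claim that $\min d\le\frac\varepsilon2(u_1-u_0)$. If not, the curve
$$u\longmapsto\big(\sigma(u),\ z_-(u)+\tfrac\varepsilon2(u-u_0)\big)$$
stays in the strip. For small $\kappa$ it is tangent to $C_\kappa$. Its image under $g$ then contradicts $(*)$.

Summing over the intervals and their complement proves (1). ∎

The next lemma is the only place where Theorem A uses (a) or (b).

**Lemma 4.** *For every $K$ and $\kappa$ there are a $\kappa$-stretching $g$ and open $X$-orbit segments $\ell_1,\dots,\ell_N$, of time-length $2$, such that $g(\ell_i)$ meets $\operatorname{int}D_i$ in at least $K$ points for each $i$.*

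*Proof.* The intersections are transverse, so all the conditions are $C^1$-open. It suffices to find a $C^1$ diffeomorphism satisfying them.

*Case (b).* The map $Df^{-n}$ expands area on $TM/E^u\cong E$ exponentially. Hence the areas of the embedded discs $f^{-n}D_i$ tend to infinity. Their tangent planes converge uniformly to $E$. By the area formula in the cores of the charts, for every large $n$ and every $i$, some vertical $\{w\}\times(-1,1)$ meets $f^{-n}(\operatorname{int}D_i)$ at least $K$ times. Take $g=f^n$.

*Case (a).* Let $D$ be a $C^1$ disc transverse to $\mathcal N$. Call $y$ a *$K$-point for $D$* if every curve tangent to $\mathcal N$, of length $2$ and centered at $y$, meets $\operatorname{int}D$ in at least $K$ points. We make two observations.

(i) If $y$ is a $K$-point for $D$ and $G\in\mathcal S$, then $G^{-1}y$ is a $K$-point for $G^{-1}D$. This is immediate from the definition of $\mathcal S$.

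(ii) If $y\in\operatorname{int}D$ is recurrent for the flow of $e^u$, then $f^{-n}y$ is a $K$-point for $f^{-n}D$ for all large $n$. Indeed, the unstable leaf of $y$ is not closed, so it meets $\operatorname{int}D$ in infinitely many points. The $f^n$-images of the curves centered at $f^{-n}y$ converge to this leaf on compact sets, by domination and unique integrability.

Fix a recurrent point $y_0$ of the flow of $e^u$. Put $G_0=\mathrm{id}$. We construct $G_i\in\mathcal S$ so that each of $G_i^{-1}D_1,\dots,G_i^{-1}D_i$ has a $K$-point.

By chain recurrence, there is a pseudo-orbit with arbitrarily small jumps from $y_0$ to the interior of $G_{i-1}^{-1}D_i$. Realize each jump by a diffeomorphism $C^1$-close to the identity. Since $\mathcal S$ is an open semigroup, this gives $G\in\mathcal S$ with $G(y_0)\in\operatorname{int}G_{i-1}^{-1}D_i$. By (i) and (ii), $G_i=G_{i-1}Gf^n$ works for large $n$.

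Finally, let $y_i$ be a $K$-point for $G_N^{-1}D_i$. Take $g=G_Nf^n$ with $n$ large, and center $\ell_i$ at $f^{-n}y_i$. ∎

## 5. The fixed point argument

Choose a countable union $V$ of $X$-orbits such that, in each chart, the countable set
$$V_a=\{w\in B_3:\Psi_a(w,0)\in V\}$$
is dense in $B_3$.

An *elementary path* in chart $a$ is a path in $B_3$ obtained by projecting $\Psi_a^{-1}\Psi_b(s\times\{z\})$ to the base. Here $b$ is any chart, possibly $a$, the number $z$ is rational, and $s$ is a straight segment with endpoints in $V_b$. An *admissible path* is a finite concatenation of elementary paths in one chart, of total length at most $50$. There are countably many admissible paths, and they are piecewise analytic.

Let $\zeta$ be $10^{-3}$-controlled. By (1), any path $\sigma$ in $B_3$ of length at most $100$ has a lift tangent to $\zeta$ from each height in $[-3,3]$. Along the lift the height changes by less than $1/4$. This defines an increasing holonomy map
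$$h_\sigma:[-3,3]\to(-4,4).$$
Extend it by constants to a continuous nondecreasing map of $\mathbb R$.

Along the orbits in $V$, changes of chart translate $z$, and only countably many translations occur. A *word* $W$ is a formal finite composition of such translations and of admissible paths from any charts. We allow the empty word, and we do not require consecutive paths to fit together. Given $\zeta$, a word defines a continuous nondecreasing map $\mathbb R\to\mathbb R$, also written $W$.

A *test* is a triple $(\sigma_0,\sigma_1,W)$, where $\sigma_0,\sigma_1$ are admissible paths in the same chart with the same endpoints. Its *error* for $\zeta$ is
$$\sup_{|z|\le2}\big|W(h_{\sigma_0}z)-W(h_{\sigma_1}z)\big|.$$

**Proposition 5.** *There are $\varepsilon_m$-controlled plane fields $\zeta^m$, with $\varepsilon_m\to0$, such that the error of every test tends to zero.*

*Proof.* There are countably many tests. So it suffices to fix finitely many tests and $0<\varepsilon\le10^{-3}$, and to find an $\varepsilon$-controlled field for which their errors are at most $\varepsilon$.

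*Step 1: constants.* For each test, join $\sigma_0$ to $\sigma_1$ by the straight-line homotopy. All its paths have length at most $50$, and it is analytic on each of finitely many compact rectangles.

Call a base point in a chart *generic* if it is off $\partial B_3$, is a regular value of all the relevant analytic pieces, and is not in the image of an edge of a rectangle. Almost every point is generic. The finite fibers of an analytic map on a compact rectangle have uniformly bounded cardinality [BM, Theorem 3.14]. So there is $n_0\ge1$ such that a generic point has at most $n_0$ preimages under each homotopy. Put
$$r=2Nn_0\cdot(\text{number of tests}).$$

Choose $K>16r^2/\varepsilon$. Then choose $\kappa$ by Lemma 3, and $g$ and the $\ell_i$ by Lemma 4. Move each $\ell_i$ slightly so that its orbit passes only over generic points. Extend it to time-length $3$, so that it contains $K$ complete fibers $J_{i1},\dots,J_{iK}$ of $R_i$, over points of $g^{-1}(\operatorname{int}D_i)$. All the $J_{ik}$ are disjoint.

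*Step 2: decomposing the homotopies.* In a given chart, let $Z\subset B_3$ be the set of $w$ for which $\{w\}\times[-4,4]$ meets some $\ell_i$. Each $\ell_i$ meets at most two such verticals, so $|Z|\le2N$.

Choose small disjoint discs $U_w$ about the points $w\in Z$. If $J_{ik}$ meets $\overline B_3\times[-3,3]$, then it lies over some $w\in Z$. The nearby fibers of $R_i$ form a *slab* $T_{ik}$ over $U_w$, bounded by two graphs. These graphs lie in the top and bottom of $R_i$, so they will be integral surfaces of every $\zeta_t$. For small $U_w$ the slabs are disjoint.

Each homotopy crosses $Z$ at most $2Nn_0$ times. Reparametrize its square slightly so that the crossings occur one at a time. We can then pass from $\sigma_0$ to $\sigma_1$, through paths of length less than $100$, by two kinds of moves:

- homotopies in $B_3\setminus Z$ with fixed endpoints;
- insertions of a short loop contained in some $U_w$.

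There are at most $r$ insertions in all the tests together.

Now apply Lemma 2, taking $O_{ik}$ to be a very small neighborhood of the foot of $g(J_{ik})$. Call $(i,k)$ *active* for $t$ if $t_{ik}>0$. If the $O_{ik}$ are small enough, then in $\overline B_3\times[-3,3]$ the curvature of $\zeta_t$ lies in the active slabs, and its projection misses all the homotopies of the first kind. These homotopies therefore do not change the holonomy on $[-2,2]$.

*Step 3: the effect of an insertion.* Suppose that a loop is inserted at $w'\in U_w$. Let $H$ be its holonomy, and let $\beta$ be the part of the path after the insertion. Let $I_{ik}$ be the interval of heights of $T_{ik}$ over $w'$, taken to be empty if there is no such slab.

The lift arrives over $w'$ at a height $z$ with $|z|<9/4$. Lifts of paths in $U_w$ can neither enter nor leave a slab. Thus, if $z$ lies in no active $I_{ik}$, we can contract the loop with all lifts avoiding the curvature, and $H(z)=z$. Otherwise $z$ and $H(z)$ lie in the same active $I_{ik}$.

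By monotonicity, the insertion changes the final value in the test by at most
$$\max_{(i,k)\text{ active}}\operatorname{length}\big(Wh_\beta(I_{ik})\big).\tag{2}$$

*Step 4: choosing $t$.* Let $m_{ik}(t)$ be the sum, over all insertions in all the tests, of the lengths of $Wh_\beta(I_{ik})$ computed for $\zeta_t$. (Measuring an interval by summing the lengths of its images is a device I know from [DKN].) Each $m_{ik}$ is continuous on $T_K$.

For a given insertion the intervals $I_{ik}$ are disjoint, and $Wh_\beta$ is nondecreasing with range of length at most $8$. Therefore
$$\sum_k m_{ik}(t)\le8r\qquad\text{for all }i\text{ and }t.$$
Put $b=16r/K$, write $x_+=\max(x,0)$, and define $\Phi:T_K\to T_K$ by
$$\Phi_{ik}(t)=\frac{(b-m_{ik}(t))_+}{\sum_{j=1}^K(b-m_{ij}(t))_+}.$$
The denominator is at least $Kb-8r=8r$, so $\Phi$ is continuous. By Brouwer's theorem it has a fixed point $t$.

At this point every active pair satisfies $m_{ik}(t)<b$. By (2), every test has error at most
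$$rb=16r^2/K<\varepsilon.$$
By Lemma 3, $\zeta_t$ is $\varepsilon$-controlled. ∎

## 6. Proof of Theorem A

Take the sequence $\zeta^m$ of Proposition 5, and fix a nonprincipal ultrafilter on $\mathbb N$. Limits and the phrase "almost all $m$" refer to this ultrafilter. Holonomies and words applied to the $m$-th term of a sequence are computed for $\zeta^m$.

**States.** Let $\phi$ be the flow of $X$. A *state* with *position* $y\in V$ is a sequence $(\phi_{s_m}y)$ with $\lim s_m=0$. In a chart with $y\in\Psi_a(B_3\times(-4,4))$, it has coordinates $(w,z_m)$ for almost all $m$.

Two states with the same position are *equivalent* if
$$\lim W(z_m)=\lim W(z_m')\qquad\text{for every word }W.$$
This does not depend on the chart, because words include the changes of chart.

A state at height in $(-2,2)$ can be continued along an admissible path $\sigma$ starting at $w$, by applying $h_\sigma$ to each term. Continuation respects equivalence, since $W\circ h_\sigma$ is again a word. By Proposition 5, the resulting class depends only on the endpoint of $\sigma$.

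**Plaques.** Take a class with position in $\Psi_a(B_3\times(-3/2,3/2))$. Continue it along straight segments to all points of $V_a$. Call the resulting set of classes a *plaque*. Its positions form the graph of a function $\varphi$ on $V_a$, and $|\varphi|<2$ by (1).

By path independence, any two classes of a plaque are related by continuation along the straight segment between their base points, and hence along any admissible path between them. Applying (1) to the segment and its subsegments shows that $\varphi$ is $10^{-3}$-Lipschitz, and that
$$\varphi(w')-\varphi(w)=p_a(w,\varphi(w))\cdot(w'-w)+o(|w'-w|)$$
uniformly. So $\varphi$ extends to a $C^1$ function on $B_3$ whose graph is tangent to $E$.

Suppose plaques $P$ and $P'$, in charts $a$ and $b$, share a class. Take a short segment in chart $b$, starting at the base point of that class and ending in $V_b$. For almost all $m$, its lift is also the lift of an elementary path in chart $a$. So all nearby classes of $P'$ belong to $P$. The size of this neighborhood is uniform when the common class lies over $B_2$ in chart $a$.

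**Leaves.** Consider finite chains of classes in which consecutive classes share a plaque. Measure each step by the intrinsic distance in the graph of that plaque. The infimum of total lengths defines a distance on the set of classes, possibly infinite.

Take a class in the core of a chart, and let $P$ be its plaque in that chart. Any chain can be subdivided into arbitrarily short steps, with almost no increase in length. By the preceding paragraph, there is a uniform $r_0>0$ such that every chain of length less than $r_0$ from this class stays in $P$. Hence the ball of radius $r_0/3$ about the class is isometric to a dense subset of a ball in the graph of $P$.

The metric completion of the set of classes is therefore a disjoint union of complete surfaces without boundary. The position map extends to a $C^1$ isometric immersion of each, tangent to $E$. These are our leaves.

**The leaves cover $M$.** Let $(w,z)$ lie in a core. Choose $w_j\in V_a$ converging rapidly to $w$. Lift to $\zeta^m$, starting at $(w,z)$, the short polygonal path that runs from $w$ through $\dots,w_2,w_1$. The endpoints form a state over $w_1$. By (1), its plaque satisfies $\varphi(w_j)\to z$. So its leaf contains $(w,z)$.

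**The leaves do not cross.** Two states on the same vertical are ordered: either $z_m\le z_m'$ for almost all $m$, or the reverse holds. This order is preserved by holonomy and by changes of chart.

Suppose a path in one leaf is obtained from a path in another leaf, or in the same leaf, by flowing for a small continuous time $s(u)$. Subdivide the paths so that corresponding pieces lie in plaques of a common chart. Near the subdivision points choose verticals in $V$, and continue one representative state of each leaf from vertical to vertical. Their order never changes. So all the successive pairs of graphs are weakly ordered in the same way, and $s$ cannot take both signs. This excludes topological crossings.

We have constructed a branching foliation. Facts (F1) and (F2) complete the proof. ∎

## 7. Proof of Theorem B(1)

Let $f$ be weakly partially hyperbolic and satisfy (a) or (b). Theorem A applies on a finite cover, so the conclusions of (F2) hold. We use the growth argument of [BBI, BI].

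Suppose that $M$ is finitely covered by $S^2\times S^1$, by $\mathbb T^3$, or by a Heisenberg nilmanifold. Let $G$ be $\mathbb R$, $\mathbb R^3$, or the Heisenberg group, respectively. After projecting $\widetilde M$ to $G$, a lift $\tilde f$ is at bounded distance from an automorphism $A$ of $G$ that preserves a lattice.

If all eigenvalues of $A$ had modulus at most one, the Lipschitz constants of $A^n$ would grow polynomially. So would the diameter of $\tilde f^n(J)$, for an unstable arc $J$. Since $G$ has polynomial volume growth, (F2) would bound the length of $\tilde f^n(J)$ polynomially, which is false. Hence
$$A\text{ has an eigenvalue of modulus greater than one.}\tag{3}$$
This excludes $G=\mathbb R$. By (F2), **we have $\widetilde M\cong\mathbb R^3$ for every $M$ carrying such an $f$.**

If $M$ is Seifert with non-hyperbolic base, it must now be flat or have Nil geometry [Sc]. The automorphism $A$ normalizes the finite holonomy group $F$, and after passing to a power it centralizes $F$.

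In the Nil case, (3) says that $A$ is hyperbolic on the abelianization. A rational matrix of finite order commuting with a hyperbolic element of $GL_2(\mathbb Z)$ is $\pm I$. So $F\subset\{\pm I\}$.

In the flat case, suppose $F\ne1$. Since $\pi_1(M)$ acts freely, the fixed space of a nontrivial element of $F$ is a nonzero proper rational subspace. This subspace is $A$-invariant. By (3), $\mathbb Q^3$ then splits into an $A$-invariant line and an invariant plane on which $A$ is hyperbolic. The group $F$ acts by $\pm I$ on each summand and does not contain $-I$. So $|F|\le2$.

Conversely, when $F=1$, use an automorphism with eigenvalues $\lambda^{-1}<1<\lambda$. When $F=\{1,\iota\}$, conjugate so that $\pi_1(M)$ is generated by a lattice $\Gamma\subset G$ and a map $x\mapsto b\,\iota(x)$, with $\iota(b)=b$ and $b^2\in\Gamma$. In each listed case $\iota$ has a rational two-dimensional eigenspace. So it commutes with a rational automorphism that has integer characteristic polynomial and eigenvalues $\lambda^{-1}<1<\lambda$. A power of this automorphism preserves $\Gamma$ and $b\Gamma$, and descends to the required diffeomorphism. Compare [HP15, Appendix A]. ∎

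## 8. Horizontality

Assume the hypotheses of Theorem B(2), and that $f\in\mathcal S$. A *transversal* means a piecewise $C^1$ curve on which $\alpha>0$. The first lemma is a repeller argument of the kind used in [HPS].

**Lemma 6.** *Let $\Lambda$ be a nonempty $f$-invariant set. Suppose each of its points is the center of a disc of uniform size, tangent to $E$ and contained in $\Lambda$. Then $\Lambda$ is dense.*

*Proof.* By Arzelà–Ascoli, $\overline\Lambda$ has the same property. So the union $U$ of the open unstable arcs of radius $1$ centered on $\overline\Lambda$ is open. We have $f^{-1}(\overline U)\subset U$ and $\bigcap_{n\ge0}f^{-n}U=\overline\Lambda$. Chain recurrence forces $U=M$, and hence $\overline\Lambda=M$. ∎

**Lemma 7.** *There is a transversal from any point of $M$ to any other.*

*Proof.* Let $I(x)$ be the open set of endpoints of transversals starting at $x$. If $y\in\partial I(x)$, then every point reached from $y$ lies in $I(x)$, and every point from which $y$ is reached lies outside $\overline{I(x)}$.

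It follows that near $y$ the set $\partial I(x)$ is a Lipschitz graph of uniform size, whose chords become tangent to $E$ as their lengths tend to zero. It is thus a $C^1$ disc tangent to $E$. It also follows that no closed transversal passes through $y$.

If some $I(x)\ne M$, then $\bigcup_x\partial I(x)$ is dense by Lemma 6. But closed transversals exist, as one sees by closing up a recurrent unstable leaf, and they cover an open set. This is a contradiction. ∎

*Proof of Theorem B(2).* Branching foliations exist by Theorem A. Take any one, and let $\mathcal F$ be an approximating foliation as in (F1). Suppose the branching foliation has a vertical leaf. Then so does $\mathcal F$. Let $\pi:\hat M\to\mathbb H^2$ be the pull-back of the circle bundle to the universal cover of $S$.

*Step 1: walls.* The foliation $\mathcal F$ has a leaf that is isotopic to the preimage of a curve with quasigeodesic lifts. If there is no compact leaf, this is (F3). If there is a compact leaf, it is incompressible and has zero intersection number with every loop contained in a leaf, hence with the fiber. By (F3) it is isotopic to a torus over an essential simple closed curve.

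A lift of this leaf to $\hat M$ is a separating cylinder, so it meets each small foliated box in at most one plaque. The lift of $c$ therefore takes it to a properly embedded cylinder tangent to $E$, moving points a bounded distance. This cylinder separates $\hat M$ into a positive and a negative side. The projections of the two sides accumulate in $\partial\mathbb H^2$ only on complementary closed arcs $A^+$ and $A^-$, respectively. Call any cylinder with these properties a *wall*.

Lifts of $f^{\pm1}$ induce quasi-isometries of $\mathbb H^2$, so they take walls to walls. By Lemma 6, walls pass through a dense subset of $\hat M$. A transversal crosses a wall only from the negative to the positive side. Since closed transversals cover an open set, $\hat M$ contains none.

*Step 2: a section of $\pi^*TS$.* Cover $M$ by finitely many open sets such that each point of the $j$-th lies on a transversal from a fixed point $a_j$ to a fixed point $b_j$, inside a fixed small ball. By Lemma 7, join $b_j$ to $a_{j+1}$ cyclically by transversals. Then every point of $M$ lies on a closed transversal in one fixed free homotopy class. By Step 1, this class projects to a nontrivial conjugacy class $\mathcal C$ of $\pi_1(S)$.

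For $\gamma\in\mathcal C$, let $U_\gamma\subset\hat M$ be the open set of points $x$ that are joined to $\gamma x$ by a transversal. These sets cover $\hat M$, and $\pi_1(S)$ permutes them. Choose a subordinate, locally finite, equivariant partition of unity $\rho_\gamma$.

Let $\gamma^\pm\in\partial\mathbb H^2$ be the attracting and repelling fixed points of $\gamma$. Write $e(w,a)$ for the unit vector at $w\in\mathbb H^2$ pointing to $a\in\partial\mathbb H^2$. Define the continuous equivariant section
$$v(x)=\sum_{\gamma\in\mathcal C}\rho_\gamma(x)\big(e(\pi x,\gamma^+)-e(\pi x,\gamma^-)\big).$$

*Step 3: $v$ has no zero.* Fix $x$. The finitely many $U_\gamma$ with $\rho_\gamma(x)>0$ have a common point $y$ lying on a wall. For these $\gamma$ and all $n\ge1$, the point $\gamma^ny$ is on the positive side of the wall and $\gamma^{-n}y$ is on the negative side. Hence $\gamma^\pm\in A^\pm$.

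Let $\nu(w)$ be the unit vector that bisects the visual angle of $A^+$ at $w$. Then
$$\big\langle\nu(w),\ e(w,\gamma^+)-e(w,\gamma^-)\big\rangle\ge0,\tag{4}$$
with equality only if $\gamma^+$ and $\gamma^-$ are the two endpoints of $A^+$.

So $v(x)\ne0$, except possibly when all these $\gamma$ have the same axis. In that case they are equal: they have the same translation length, and no nontrivial element of $\pi_1(S)$ is conjugate to its inverse. Then again $v(x)\ne0$.

*Step 4: the contradiction.* On the wall first constructed, (4) gives $\langle\nu(\pi x),v(x)\rangle\ge0$ at every point. This wall contains a loop homotopic to the fiber, and $\nu$ is a nonvanishing vector field on all of $\mathbb H^2$. So $v$ has degree zero along the fibers.

We can therefore average the angle of $v$ over each fiber, as in [HP, §8]. The result is a nonvanishing vector field on $S$, contradicting $\chi(S)\ne0$. Thus the branching foliation is horizontal, and so is $\mathcal F$.

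*Step 5: the Euler number.* Suppose $\mathcal F$ has a compact leaf. By (F3) it is isotopic to a surface transverse to the fibers, so $\operatorname{eu}(M)=0$. The Euler class of $E\cong T\mathcal F$ is nonzero on this leaf, so $E$ has no nowhere zero section.

Otherwise (F3) makes all of $\mathcal F$ transverse to the fibers. The Milnor–Wood inequality [W] gives $|\operatorname{eu}(M)|\le|\chi(S)|$. Also, $E$ and $\pi^*TS$ have the same Euler class, up to sign. If $E$ has a nowhere zero section, this class vanishes. The Gysin sequence then shows that $\operatorname{eu}(M)$ divides $\chi(S)$, so $M$ finitely covers $T^1S$. ∎

## 9. Proof of Corollary C

The first assertion was proved in §7.

If $f$ is robustly transitive, then $f$ or $f^{-1}$ is weakly partially hyperbolic [DPU, BDP]. A stably ergodic diffeomorphism has a dominated splitting [BFP]. Here robustness and stability refer to the $C^1$ topology; see [P18, §2].

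A dominated splitting in dimension three has a one-dimensional extremal bundle. If $f$ preserves volume, domination forces this bundle to be uniformly expanded by $f$ or by $f^{-1}$.

So in all three cases $f$ or $f^{-1}$ is chain recurrent and weakly partially hyperbolic. The first item follows from $\widetilde M\cong\mathbb R^3$, and the third from (3).

For the second item, apply Theorem B(2), passing to the double cover that orients $E^u$ if necessary. That cover is either a bundle over $S$ with Euler number $\operatorname{eu}(M)/2$, or the pull-back of $M$ to a double cover of $S$. In every case $|\operatorname{eu}(M)|\le2|\chi(S)|$. ∎
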